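\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{q}[thm]{Question}
\numberwithin{equation}{section}

\title[Prescribing the Martin boundary]{Prescribing the Martin boundary of a Riemann surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract} Every non-empty compact metrizable space is the Martin boundary of a Riemann surface, and every metrizable Choquet simplex is the set of normalized positive harmonic functions on a Riemann surface.
\end{abstract}

\maketitle

\section{Introduction}

Let $R$ be a connected Riemann surface which is hyperbolic, in the sense that it has a Green function $G$, and fix a point $o \in R$. The Martin boundary $\Delta$ of $R$ consists of the harmonic functions that are limits of the kernels
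\begin{equation}\label{kernel}
K(\, \cdot \, ,y) = \frac{G(\, \cdot \, ,y)}{G(o,y)}
\end{equation}
along sequences of points $y$ leaving every compact set, cf. \cite{M}, \cite{CC2}. In the topology of locally uniform convergence $\Delta$ is a compact metrizable space, and its homeomorphism type is a conformal invariant of $R$. For the disc it is a circle. For infinitely connected plane domains it can be very different from the Euclidean boundary, see e.g. \cite{An}, but Nadirashvili proved in \cite{Na} that the Martin compactification of a plane domain always embeds in the two-sphere. He conjectured that no restriction remains when infinite genus is allowed, so that every compact metrizable space is the Martin boundary of a surface.\footnote{The conjecture in \cite{Na} is paraphrased from memory.}

The classical examples of infinite genus control the number of minimal harmonic functions. T\^oki and Sario constructed hyperbolic surfaces on which all positive harmonic functions are constant, \cite{To}, \cite{AS}, and for these $\Delta$ is a point. Heins showed in \cite{He} that a single end can carry any finite number of minimal boundary points, and ends with countably many and with continuum many were found by Kuramochi, \cite{K}, and by Constantinescu and Cornea, \cite{CC1}. We know of no earlier construction which prescribes the topology of $\Delta$ in general.

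In this paper we prove the conjecture. There are two steps. In the first, a Choquet simplex is approximated by a sequence of stochastic matrices, that is, by a Bratteli diagram with weights. This is an approximate intertwining in the sense of Elliott, \cite{E}. We use the tolerance for summable errors to add edges of small weight to the diagram, a technique which appears for projective systems of non-negative matrices in Section 5 of \cite{Th}. In the second step each edge is replaced by a flat cylinder, and the cylinders that meet at a vertex are welded by a fine interval exchange. Forcing harmonic functions to be almost constant along a curve by fine identifications is the idea behind T\^oki's examples, and the passage from networks to surfaces is known from the work of Lyons, \cite{L}. In our version the height function of the cylinders is exactly the Green function, and this makes it possible to determine all limits of \eqref{kernel}, cf. Proposition \ref{main}. The outcome is the following.

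\begin{thm}\label{intro} Every non-empty compact metrizable space is homeomorphic to the Martin boundary of a hyperbolic Riemann surface. The surface can be chosen such that all points of its Martin boundary are minimal.
\end{thm}

The harmonic measure can be prescribed at the same time, cf. Theorem \ref{measure}. The construction also shows that every metrizable Choquet simplex is the simplex of normalized positive harmonic functions on a surface, with the constant function at any given point, and that the minimal Martin boundaries of surfaces are exactly the non-empty Polish spaces. See Theorem \ref{simplex} and Corollary \ref{polish}.

\section{The Martin boundary of a regular surface}

All compact convex sets below are non-empty metrizable subsets of locally convex spaces. For such a set $S$ we write $A(S)$ for the space of continuous real affine functions on $S$ with the supremum norm. We use three standard facts, cf. \cite{Al}: the set $S$ can be identified with the positive unital functionals on $A(S)$; a subspace of $A(S)$ is dense when it contains $1$ and separates points; and every element of $A(S)$ attains its maximum at an extreme point.

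\begin{lemma}\label{dual} Let $S,S'$ be compact convex sets and $\mathcal H$ a real vector space. Let $\Psi : \mathcal H \to A(S)$ and $\Theta : \mathcal H \to A(S')$ be linear maps with dense ranges such that $\max \Psi\varphi = \max \Theta\varphi$ for all $\varphi$. There is an affine homeomorphism $T : S' \to S$ such that $\Theta\varphi = (\Psi\varphi) \circ T$ for all $\varphi$.
\end{lemma}
\begin{proof} Applying the assumption to $\pm\varphi$ we see that $\Psi\varphi \mapsto \Theta\varphi$ is a well-defined isometry. It extends to a linear isometry of $A(S)$ onto $A(S')$ which preserves maxima and minima. The extension and its inverse are therefore positive and unital, and $T$ is the restriction of the adjoint to $S'$.
\end{proof}

Let $R$ be a hyperbolic Riemann surface. We normalize the Green function so that its singularity is $-\frac{1}{2\pi}\log|z|$. The set $H(R,o)$ of positive harmonic functions $h$ on $R$ with $h(o) = 1$ is a metrizable Choquet simplex in the topology of locally uniform convergence. The Martin boundary $\Delta$ is a closed subset of $H(R,o)$ which contains all extreme points. These are called the \emph{minimal} points, and they form the minimal Martin boundary. The \emph{harmonic measure} is the unique probability measure on the minimal points whose barycenter is the constant function $1$. See \cite{M} and \cite{CC2}.

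We write $y \to \infty$ when $y$ leaves every compact subset of $R$, and $y_j \to h$ when $y_j \to \infty$ and $K(\, \cdot \, ,y_j) \to h$. By Harnack's inequality $K(x,y)$ stays bounded as $y \to \infty$, uniformly for $x$ in a compact set. In particular, every sequence $y_j \to \infty$ has a subsequence which converges to a point of $\Delta$.

The surface is \emph{regular} when $G(o,y) \to 0$ as $y \to \infty$. For a regular surface we let $\mathcal H$ be the vector space of bounded functions $\varphi$, each defined outside a compact set, for which $G(o,\, \cdot \,)\varphi$ is harmonic. Two such functions are identified when they agree outside a compact set.

\begin{lemma}\label{theta} Let $R$ be regular. There is a linear map $\Theta : \mathcal H \to A(H(R,o))$ with dense range such that
\begin{equation}\label{thetalim}
\lim_{j\to\infty} \varphi(y_j) = (\Theta\varphi)(h) \quad \text{when } y_j \to h \in \Delta ,
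\end{equation}
and $\max \Theta\varphi = \limsup_{y\to\infty}\varphi(y)$.
\end{lemma}
\begin{proof} Let $\varphi \in \mathcal H$. Choose a smooth function $\psi$ on $R$ which equals $G(o,\, \cdot \,)\varphi$ outside a compact set. Then $\sigma = -d{*}d\psi$ is a signed measure of compact support. The function $\psi - \int G(x,\, \cdot \,) \, \mathrm d\sigma(x)$ is harmonic on $R$, and it tends to $0$ at infinity since $R$ is regular. Hence it vanishes, and
$$
\varphi(y) = \int K(x,y) \, \mathrm d\sigma(x)
$$
for $y$ outside a compact set. Put
\begin{equation}\label{thetadef}
(\Theta\varphi)(h) = \int h \, \mathrm d\sigma .
\end{equation}
Then \eqref{thetalim} holds. Since $\Delta$ contains the extreme points of $H(R,o)$, it follows from \eqref{thetalim} that $\Theta\varphi$ is independent of the choice of $\psi$, that $\Theta$ is linear, and that $\max\Theta\varphi$ is as stated. For $x \in R$ the function $K(x,\, \cdot \,)$ is in $\mathcal H$, and $\Theta$ takes it to evaluation at $x$. The evaluations separate points and evaluation at $o$ is the constant $1$, so the range is dense.
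\end{proof}

\section{Convex sets and stochastic matrices}

Let $S$ be a compact convex set. A \emph{sample} of $S$ is a finite set $V$ together with points $q_v \in S$ and non-negative functions $f_v \in A(S)$, $v \in V$, such that $\sum_v f_v = 1$. Some of the $f_v$ may be zero. A sample defines positive unital maps $\rho : A(S) \to \mathbb R^V$ and $E : \mathbb R^V \to A(S)$ by
$$
(\rho a)(v) = a(q_v), \qquad Eg = \sum_{v \in V} g(v) f_v .
$$
We give $\mathbb R^V$ the supremum norm, so both maps are contractions.

A \emph{diagram} for $S$ consists of samples $(V_n,\rho_n,E_n)$, $n \geq 0$, where the sets $V_n$ are disjoint and $V_0$ has one element, and of stochastic matrices $P_n$ over $V_n \times V_{n-1}$, $n \geq 1$, such that
\begin{enumerate}
\item[1)] $\lim_{n\to\infty} E_n\rho_n a = a$ for all $a \in A(S)$,
\item[2)] $\left\|E_n\rho_nE_{n-1} - E_{n-1}\right\| \leq 2^{-n}$ for all $n \geq 1$, and
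\item[3)] $\left\|P_n - \rho_nE_{n-1}\right\| \leq 2^{-n}$ for all $n \geq 1$.
\end{enumerate}
Here the rows of $P_n$ sum to $1$ and $P_n$ is viewed as a map $\mathbb R^{V_{n-1}} \to \mathbb R^{V_n}$. An \emph{edge} of level $n$ is a pair $(v,w) \in V_n \times V_{n-1}$ with $P_n(v,w) > 0$. The \emph{limit set} of the diagram is the set of limits of convergent sequences $(z_j)$ in $S$ for which $z_j$ lies on the segment from $q_{v_j}$ to $q_{w_j}$, where $(v_j,w_j)$ are edges whose levels tend to infinity.

\begin{lemma}\label{intertwine} Let $g_n \in \mathbb R^{V_n}$, $n \geq N$, be vectors with $\|g_n\| \leq M$ such that the numbers $e_n = \|g_n - P_ng_{n-1}\|$, $n > N$, are summable. Then $a = \lim_n E_ng_n$ exists in $A(S)$,
$$
\|a - E_Ng_N\| \ \leq \ 2^{1-N}M + \sum_{n > N} e_n ,
$$
and $\lim_n \|g_n - \rho_n a\| = 0$.
\end{lemma}
\begin{proof} By 2) and 3) we have $\|E_nP_n - E_{n-1}\| \leq 2^{1-n}$. Hence
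$$
\|E_ng_n - E_{n-1}g_{n-1}\| \leq e_n + 2^{1-n}M ,
$$
which gives the first two assertions. The third holds because 3) implies that
$$
\|g_n - \rho_na\| \leq e_n + 2^{-n}M + \|E_{n-1}g_{n-1} - a\| . \qedhere
$$
\end{proof}

Let $p \in S$. For $g \in \mathbb R^{V_N}$ we apply the lemma to $g_N = g$ and $g_n = P_n \cdots P_{N+1}g$, and evaluate the limit $a$ at $p$. The number $a(p)$ is a positive unital functional of $g$, so it equals $m_N(g) = \sum_v m_N(v)g(v)$ for a probability vector $m_N$ on $V_N$. Since $g$ and $P_{N+1}g$ give the same limit,
\begin{equation}\label{consistent}
m_{n-1}(w) = \sum_{v \in V_n} m_n(v)P_n(v,w)
\end{equation}
for all $n \geq 1$ and $w \in V_{n-1}$. The estimate in the lemma shows that
\begin{equation}\label{mestimate}
\left|m_n(g) - (E_ng)(p)\right| \leq 2^{1-n}\|g\|
\end{equation}
for $g \in \mathbb R^{V_n}$. We say that $p$ is \emph{faithful} for the diagram when $m_n(v) > 0$ for all $n$ and all $v \in V_n$.

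\section{Constructions with cylinders}

\subsection{Welding}

By a circle we mean a space $\mathbb R/\ell\mathbb Z$, $\ell > 0$, with its orientation and its length measure $\mathrm ds$. Let $J^+$ and $J^-$ be finite disjoint unions of circles with the same total length $L$. An \emph{interval exchange} $\tau : J^+ \to J^-$ is obtained by cutting $J^+$ and $J^-$ into finitely many arcs, pairing the arcs of $J^+$ with arcs of $J^-$ of the same length, and mapping each arc onto its partner by a translation.

Let $b > 0$. We weld $J^+ \times [0,b)$ to $J^- \times (-b,0]$ by identifying each of the closed arcs in $J^+ \times \{0\}$ with its partner in $J^- \times \{0\}$. The result $\Sigma_\tau$ is a Riemann surface, a priori not connected. Indeed, let $t$ denote the second coordinate. Away from the end points of the arcs $z = s+it$ is a local coordinate. At the image of an end point an even number $2r$ of half discs, alternately upper and lower, are joined in a cycle, and there $(z-z_0)^{1/r}$ is a local coordinate, where $z_0$ is the center of the relevant half disc. It follows that $t$ is harmonic on all of $\Sigma_\tau$. We call the set $\{t=0\}$ the \emph{seam}.

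\begin{lemma}\label{weld} For every $\epsilon > 0$ there is an interval exchange $\tau$ such that the seam is connected and every harmonic function $h$ on $\Sigma_\tau$ with $|h| \leq 1$ has oscillation at most $\epsilon$ on the seam.
\end{lemma}
\begin{proof} For $k \geq 1$ cut $J^+$ into arcs $I_i$ and $J^-$ into arcs $I'_j$, all of length at most $1/k$. Cut each $I_i$ into arcs $I_{ij}$ and each $I'_j$ into arcs $I'_{ji}$ such that
$$
|I_{ij}| = |I'_{ji}| = L^{-1}|I_i||I'_j| ,
$$
and let $\tau_k$ take $I_{ij}$ to $I'_{ji}$. Every circle of $J^+$ is attached to every circle of $J^-$, so the seam is connected. The image of $\mathrm ds$ under $s \mapsto (s,\tau_k s)$ gives the rectangle $I_i \times I'_j$ the mass $L^{-1}|I_i||I'_j|$. As $k \to \infty$ it therefore converges weakly to $L^{-1}\mathrm ds \, \mathrm ds'$ on $J^+ \times J^-$.

Assume for a contradiction that for each $k$ there is a harmonic function $h_k$ on $\Sigma_{\tau_k}$ with $|h_k| \leq 1$ whose oscillation on the seam exceeds $\epsilon$. After passing to a subsequence, $h_k$ converges locally uniformly on the open cylinders $J^+ \times (0,b)$ and $J^- \times (-b,0)$ to a bounded harmonic function $h$.

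Let $\chi$ be a smooth function of $t$ with compact support in $(-b,b)$ which is $1$ on $[-b/2,b/2]$. Caccioppoli's inequality on $\Sigma_{\tau_k}$ gives
$$
\int_{|t| \leq b/2} |\nabla h_k|^2 \ \leq \ 4\int h_k^2|\nabla\chi|^2 \ \leq \ 4L\int_{-b}^b \chi'(t)^2 \, \mathrm dt .
$$
Call the right-hand side $D$. It does not depend on $k$. Let $0 < \eta < b/2$. For all but finitely many $s \in J^+$ the points $(\tau_ks,-\eta)$ and $(s,\eta)$ are joined in $\Sigma_{\tau_k}$ by a vertical segment. The Cauchy--Schwarz inequality along these segments shows that
$$
\int_{J^+} \left|h_k(s,\eta) - h_k(\tau_ks,-\eta)\right|^2 \mathrm ds \ \leq \ 2\eta D .
$$
The convergence of $h_k$ is uniform on the circles where $t = \pm\eta$, so in the limit
\begin{equation}\label{product}
\frac1L \int_{J^+}\int_{J^-} \left|h(s,\eta) - h(s',-\eta)\right|^2 \mathrm ds' \, \mathrm ds \ \leq \ 2\eta D .
\end{equation}
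Each of the open cylinders is conformally an annulus. By Fatou's theorem the limits $h^{\pm}(s) = \lim_{\eta\downarrow 0} h(s,\pm\eta)$ exist almost everywhere on $J^{\pm}$, and \eqref{product} implies that $h^+(s) = h^-(s')$ for almost all pairs $(s,s')$. Thus $h^+$ and $h^-$ are almost everywhere equal to the same constant $c$. A bounded harmonic function on an annulus is the Poisson integral of its boundary values, and hence $h \to c$ uniformly as $t \to 0$.

Choose $\eta$ such that $|h-c| < \epsilon/2$ where $t = \pm\eta$. The same inequality holds for $h_k$ when $k$ is large. By the maximum principle on the compact set $\{|t| \leq \eta\}$ in $\Sigma_{\tau_k}$ it then holds on the seam. This contradicts the choice of $h_k$.
\end{proof}

\subsection{The surface of a diagram}

The rest of this section is devoted to the proof of the next proposition.

\begin{prop}\label{main} Let $S$ be a compact convex set with a diagram, let $B$ be the limit set of the diagram and let $p \in S$ be faithful. There is a regular hyperbolic Riemann surface $R$, a point $o \in R$ and an affine homeomorphism $T : H(R,o) \to S$ such that $T(\Delta) = B$ and $T(1) = p$.
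\end{prop}

Let $m_n$ be the probability vectors defined by $p$. Put $t_0 = 1$ and $t_n = 2^{-n}t_{n-1}$ for $n \geq 1$. To an edge $(v,w)$ of level $n$ we associate the cylinder
$$
C_{vw} = \left(\mathbb R/\ell_{vw}\mathbb Z\right) \times [t_n,t_{n-1}], \qquad \ell_{vw} = m_n(v)P_n(v,w) .
$$
The circumference $\ell_{vw}$ is positive since $p$ is faithful. We also need a cap. It is the cylinder $(\mathbb R/\mathbb Z) \times [1,\infty)$ with a point $o$ added at $t = \infty$, and $e^{2\pi i(s+it)}$ is a local coordinate at $o$.

For $v \in V_n$, $n \geq 1$, let $J^+_v$ be the union of the bottom circles of the cylinders $C_{vw}$. For $v \in V_0$ let $J^+_v$ be the bottom circle of the cap. For $v \in V_n$, $n \geq 0$, let $J^-_v$ be the union of the top circles of the cylinders $C_{uv}$, $u \in V_{n+1}$. All these circles lie at height $t_n$. Both $J^+_v$ and $J^-_v$ have total length $m_n(v)$, the latter by \eqref{consistent}. We weld $J^+_v$ to $J^-_v$ by an interval exchange from Lemma \ref{weld}, applied with
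$$
b = t_n/2, \qquad \epsilon = 2^{-n-1}
$$
and with $t - t_n$ as the second coordinate. This makes sense because the cylinders involved have height at least $t_n/2$. The resulting seam is denoted by $\Gamma_v$.

Let $R$ be the surface obtained from all these weldings. It is connected because the seams are connected and each $v \in V_n$, $n \geq 1$, belongs to an edge of level $n$. The height $t$ is a positive harmonic function on $R \setminus \{o\}$ which equals $-\frac{1}{2\pi}\log|z|$ in the coordinate at $o$. The sets $\{t \geq c\} \cup \{o\}$, $c > 0$, are compact and exhaust $R$. By the maximum principle $t$ is therefore the Green function with pole at $o$:
$$
G(o,\, \cdot \,) = t .
$$
In particular, $R$ is hyperbolic and regular.

Let $\mathcal H_N$ be the space of bounded continuous functions $\varphi$ on $\{t \leq t_N\}$ for which $t\varphi$ is harmonic on $\{t < t_N\}$. Every element of $\mathcal H$ is represented in some $\mathcal H_N$. For $\varphi \in \mathcal H_N$ and $n \geq N$ define $\varphi_n \in \mathbb R^{V_n}$ by letting $\varphi_n(v)$ be the mean value of $\varphi$ over $\Gamma_v$. On a cylinder $C_{vw}$ of level $n$ we put
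$$
\theta = \frac{1 - t_n/t}{1 - 2^{-n}} .
$$
This function increases from $0$ at the bottom to $1$ at the top, and $t\theta$ is an affine function of $t$.

\begin{lemma}\label{estimates} Let $\varphi \in \mathcal H_N$, $|\varphi| \leq 1$, and let $n > N$. When $n = N+1$, assume that $\varphi$ is constant on each seam $\Gamma_w$, $w \in V_N$. Then
\begin{enumerate}
\item[a)] $\|\varphi_n - P_n\varphi_{n-1}\| \leq 9 \cdot 2^{-n}$, and
\item[b)] $\left|\varphi - (1-\theta)\varphi_n(v) - \theta\varphi_{n-1}(w)\right| \leq 2^{1-n}$ on each cylinder $C_{vw}$ of level $n$.
\end{enumerate}
\end{lemma}
\begin{proof} Let $k > N$ and $v \in V_k$. On the band $|t-t_k| < t_k/2$ around $\Gamma_v$ the function $t\varphi/(2t_k)$ is harmonic and bounded by $1$, and on $\Gamma_v$ it equals $\varphi/2$. By the choice of the welding,
\begin{equation}\label{osc}
|\varphi - \varphi_k(v)| \leq 2^{-k} \quad \text{on } \Gamma_v .
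\end{equation}
In view of the assumption, \eqref{osc} holds for all $k \geq n-1$.

Consider an edge $(v,w)$ of level $k \geq n$. The mean value of the harmonic function $t\varphi$ over a horizontal circle in $C_{vw}$ is an affine function of the height. Let $\kappa_{vw}$ be its slope. If $\alpha$ and $\beta$ are the mean values of $\varphi$ over the bottom and the top circle, then
$$
\kappa_{vw} = \frac{t_{k-1}\beta - t_k\alpha}{t_{k-1}-t_k} = \beta + \frac{2^{-k}}{1-2^{-k}}(\beta-\alpha) .
$$
The last term has absolute value at most $4\cdot 2^{-k}$, and $|\beta - \varphi_{k-1}(w)| \leq 2 \cdot 2^{-k}$ by \eqref{osc}. Hence
\begin{equation}\label{slope}
|\kappa_{vw} - \varphi_{k-1}(w)| \leq 6 \cdot 2^{-k} .
\end{equation}
Let $v \in V_n$. Since $t\varphi$ is harmonic across $\Gamma_v$, its total flux out of a thin band around $\Gamma_v$ is zero. After division by $m_n(v)$ this reads
$$
\sum_{w} P_n(v,w)\kappa_{vw} \ = \ \sum_{u} \frac{\ell_{uv}}{m_n(v)}\kappa_{uv} ,
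$$
where the sums run over the edges $(v,w)$ of level $n$ and the edges $(u,v)$ of level $n+1$. Both sides are convex combinations. By \eqref{slope} the left side is within $6 \cdot 2^{-n}$ of $(P_n\varphi_{n-1})(v)$ and the right side is within $3 \cdot 2^{-n}$ of $\varphi_n(v)$. This proves a).

The function $t\left(\varphi - (1-\theta)\varphi_n(v) - \theta\varphi_{n-1}(w)\right)$ is harmonic in the interior of $C_{vw}$. By \eqref{osc} its absolute value is at most $2^{1-n}t$ on both boundary circles. Since $t$ is harmonic, b) follows from the maximum principle.
\end{proof}

Define $F : \{t \leq 1\} \to S$ such that
$$
F = (1-\theta)q_v + \theta q_w \quad \text{on } C_{vw} .
$$
This is consistent on the seams, where $F = q_v$ on $\Gamma_v$. The image of $C_{vw}$ is the segment from $q_v$ to $q_w$. Hence $B$ is the set of limits of the convergent sequences $F(y_j)$ with $y_j \to \infty$.

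\begin{lemma}\label{psi} The formula $\Psi\varphi = \lim_n E_n\varphi_n$ defines a linear map $\Psi : \mathcal H \to A(S)$ with dense range such that
\begin{equation}\label{psilim}
\lim_{y\to\infty} \big(\varphi(y) - (\Psi\varphi)(F(y))\big) = 0
\end{equation}
and $\max\Psi\varphi = \limsup_{y\to\infty}\varphi(y)$.
\end{lemma}
\begin{proof} By Lemma \ref{estimates} a) and Lemma \ref{intertwine} the limit exists and $\|\varphi_n - \rho_n\Psi\varphi\| \to 0$. Together with Lemma \ref{estimates} b) this gives \eqref{psilim}, because $\Psi\varphi$ is affine. It follows from \eqref{psilim} that $\limsup \varphi \leq \max\Psi\varphi$. The opposite inequality holds because $E_n\varphi_n$ is bounded above by the maximum of $\varphi$ on $\{t = t_n\}$.

To see that the range is dense, let $a \in A(S)$, $\|a\| \leq 1$, and fix $N$. For $k > N$ solve the Dirichlet problem on the relatively compact open set $\{t_k < t < t_N\}$, with boundary value $t_Na(q_w)$ on $\Gamma_w$, $w \in V_N$, and boundary value $0$ on $\{t = t_k\}$. Each boundary point lies on a segment in the boundary, so there is a solution $h_k$ which is continuous on the closure. By the maximum principle $|h_k| \leq t$, and then $|h_k - h_{k'}| \leq t_k$ on $\{t_k \leq t \leq t_N\}$ when $k' > k$. Hence $\varphi = \lim_k h_k/t$ is an element of $\mathcal H_N$ with $|\varphi| \leq 1$ which is equal to $a(q_w)$ on $\Gamma_w$ for each $w \in V_N$. Lemma \ref{estimates} a) applies to $\varphi$ for all $n > N$, and Lemma \ref{intertwine} gives
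$$
\|\Psi\varphi - E_N\rho_Na\| \leq 11 \cdot 2^{-N} .
$$
Since $E_N\rho_Na \to a$, we conclude that $a$ is in the closure of the range.
\end{proof}

\begin{proof}[Proof of Proposition \ref{main}] By Lemma \ref{theta}, Lemma \ref{psi} and Lemma \ref{dual} there is an affine homeomorphism $T : H(R,o) \to S$ such that $\Theta\varphi = (\Psi\varphi)\circ T$ for all $\varphi \in \mathcal H$.

Assume that $y_j \to h \in \Delta$. It follows from \eqref{thetalim} and \eqref{psilim} that $(\Psi\varphi)(F(y_j)) \to (\Psi\varphi)(Th)$ for all $\varphi$. Since $\Psi$ has dense range, $F(y_j) \to Th$. This shows that $T(\Delta) \subseteq B$. It also shows that $B \subseteq T(\Delta)$, because every sequence $y_j \to \infty$ has a subsequence converging to a point of $\Delta$.

It remains to find $T(1)$. Let $\varphi \in \mathcal H_N$, $|\varphi| \leq 1$. By \eqref{thetadef} the number $(\Theta\varphi)(1)$ is the total mass of $\sigma$. Green's formula on $\{t \geq c\} \cup \{o\}$, where $t_n < c < t_{n-1}$ and $n$ is large, gives
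$$
(\Theta\varphi)(1) = \int_{t=c} \frac{\partial (t\varphi)}{\partial t} \, \mathrm ds = \sum_{(v,w)} \ell_{vw}\kappa_{vw} .
$$
The sum is over the edges of level $n$. By \eqref{slope} and \eqref{consistent} it is within $6\cdot 2^{-n}$ of $m_{n-1}(\varphi_{n-1})$, and by \eqref{mestimate} this number converges to $(\Psi\varphi)(p)$. Thus $(\Psi\varphi)(T(1)) = (\Psi\varphi)(p)$ for all $\varphi$, and $T(1) = p$.
\end{proof}

\section{Prescribed Martin boundaries}

To apply Proposition \ref{main} we need diagrams with enough edges to make a given point faithful. They come from the following lemma.

\begin{lemma}\label{exist} Let $(V_n,\rho_n,E_n)$, $n \geq 1$, be samples of $S$ such that $E_n\rho_na \to a$ for all $a \in A(S)$, and let $(V_0,\rho_0,E_0)$ be a sample with one element. After passing to a subsequence of the former samples, the matrices
\begin{equation}\label{padding}
P_n(v,w) = \left(1-2^{-n-1}\right)f_w(q_v) + 2^{-n-1}Q_n(v,w)
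\end{equation}
define a diagram for $S$, for any choice of stochastic matrices $Q_n$ over $V_n \times V_{n-1}$.
\end{lemma}
\begin{proof} The convergence $E_n\rho_na \to a$ is uniform on the unit ball of a finite dimensional subspace, so the subsequence can be chosen recursively such that 2) holds. The matrix of $\rho_nE_{n-1}$ is the stochastic matrix $\left(f_w(q_v)\right)$, and hence \eqref{padding} implies 3).
\end{proof}

\begin{thm}\label{measure} Let $X$ be a compact metrizable space and $\mu$ a Borel probability measure on $X$. The following are equivalent.
\begin{itemize}
\item There is a regular hyperbolic Riemann surface $R$, a point $o \in R$ and a homeomorphism of the Martin boundary onto $X$ which takes the harmonic measure to $\mu$.
\item $\mu(Z) > 0$ for every non-empty set $Z \subseteq X$ which is both open and closed.
\end{itemize}
When they hold, $R$ can be chosen such that all points of the Martin boundary are minimal.
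\end{thm}
\begin{proof} Assume the second condition. Let $S$ be the simplex of Borel probability measures on $X$. We identify $X$ with the set of extreme points of $S$, and $A(S)$ with $C(X)$. Fix a metric $d$ on $X$. For $n \geq 1$ cover $X$ by finitely many open balls of radius $1/n$ with centers $q_v \in X$, $v \in V_n$, and let $(f_v)$ be a partition of unity subordinate to the cover. These samples satisfy the assumption of Lemma \ref{exist}, and we pass to the subsequence given there. For $n \geq 1$ it remains true that every point of $X$ has distance less than $1/n$ to some $q_v$, $v \in V_n$, and that $f_v$ vanishes outside the open ball of radius $1/n$ around $q_v$.

We shall choose the matrices $Q_n$ so that $\mu$ is faithful while the edges become short. For $k \geq 1$ a $k$-chain is a finite sequence in $X$, repetitions allowed, in which consecutive points have distance less than $1/k$. Being joined by a $k$-chain is an equivalence relation whose classes are open. There are therefore finitely many classes, they are closed, and they have positive measure. In a shortest $k$-chain between two points, non-consecutive points have distance at least $1/k$. By compactness there is then a number $D_k \geq 1$ such that any two points in the same class are joined by a $k$-chain with at most $D_k$ steps. Choose integers $1 = N_1 < N_2 < \cdots$ such that
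$$
N_{k+1} \geq N_k + D_k \quad \text{and} \quad 2^{1-N_{k+1}} < \mu(Z)
$$
for every class $Z$ of the $k$'th relation. Note that $N_k \geq k$. When $N_k < n \leq N_{k+1}$ and $v \in V_n$, let $Q_n(v,\, \cdot \,)$ be the uniform distribution on the non-empty set
$$
\left\{w \in V_{n-1} : \ d(q_v,q_w) < 3/k\right\} .
$$
For $Q_1$ there is only one choice. Consider the diagram defined by \eqref{padding}.

If $(v,w)$ is an edge of level $n$ and $N_k < n \leq N_{k+1}$, then $d(q_v,q_w) < 3/k$. It follows that the limit set consists of Dirac measures. It contains all of them because $\{q_v : v \in V_n\}$ is $1/n$-dense in $X$. Thus the limit set is $X$.

Let $m_n$ be the probability vectors defined by $p = \mu$. Fix $k$ and $w \in V_{N_k}$. Put $N = N_{k+1}$ and let $Z$ be the class of $q_w$ for the $k$'th relation. Since $1/N \leq 1/k$ we have $E_N\rho_N1_Z = 1_Z$, so \eqref{mestimate} gives
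$$
m_N(\rho_N1_Z) \geq \mu(Z) - 2^{1-N} > 0 .
$$
Hence there is $v_N \in V_N$ with $q_{v_N} \in Z$ and $m_N(v_N) > 0$. Take a $k$-chain $z_N, z_{N-1}, \dots, z_{N_k}$ from $q_{v_N}$ to $q_w$. For $N_k < n < N$ choose $v_n \in V_n$ with $d(q_{v_n},z_n) < 1/k$, and put $v_{N_k} = w$. Each pair $(v_n,v_{n-1})$ is an edge, and \eqref{consistent} shows that $m_{N_k}(w) > 0$. Thus $m_{N_k}$ is strictly positive for all $k$. Finally, every element of $V_{n-1}$ belongs to an edge of level $n$, so $m_{n-1}$ is strictly positive when $m_n$ is. It follows that $\mu$ is faithful.

Proposition \ref{main} now gives a regular surface and an affine homeomorphism $T : H(R,o) \to S$ with $T(\Delta) = X$ and $T(1) = \mu$. Since $X$ is the extreme boundary of $S$, all points of $\Delta$ are minimal. The only probability measure on $X$ with barycenter $\mu$ is $\mu$ itself, so $T$ takes the harmonic measure to $\mu$.

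For the converse, let $R$ be regular and let $Z \subseteq \Delta$ be non-empty, open and closed. In the Martin compactification $R \cup \Delta$ choose open sets $U \supseteq Z$ and $U' \supseteq \Delta \setminus Z$ with disjoint closures. The complement $C$ of $U \cup U'$ is a compact subset of $R$, so there is $c > 0$ with $G(o,\, \cdot \,) \geq c$ on $C$. By regularity there is $y \in U \cap R$ with $G(o,y) < c$. Brownian motion started at $y$ hits $C$ with probability at most $G(o,y)/c < 1$, and if it avoids $C$ it stays in $U$. By Doob's convergence theorem, \cite{D}, it converges almost surely to a point of $\Delta$, and the law of the limit is absolutely continuous with respect to the harmonic measure. The limit lies in $Z$ with positive probability, so $Z$ has positive harmonic measure.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro}] A non-empty compact metrizable space carries a probability measure of full support. Apply Theorem \ref{measure} to it.
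\end{proof}

\begin{cor} Every non-empty connected compact metrizable space is homeomorphic to the Martin boundary of a hyperbolic Riemann surface on which all bounded harmonic functions are constant.
\end{cor}
\begin{proof} For a connected space Theorem \ref{measure} applies to a Dirac measure. The constant function $1$ is then minimal, which means that all bounded harmonic functions are constant.
\end{proof}

In Theorem \ref{measure} the Martin boundary is as small as it can be inside $H(R,o)$. If we allow all edges instead, it becomes as large as it can be, and the simplex is then arbitrary.

\begin{thm}\label{simplex} Let $S$ be a metrizable Choquet simplex and let $p \in S$. There is a regular hyperbolic Riemann surface $R$, a point $o \in R$ and an affine homeomorphism $H(R,o) \to S$ which takes the constant function $1$ to $p$. The surface can be chosen such that $\Delta = H(R,o)$.
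\end{thm}
\begin{proof} By a theorem of Lazar and Lindenstrauss, \cite{LL}, $S$ is the inverse limit of a sequence of finite dimensional simplexes $S_n$ with surjective affine connecting maps. Let $\pi_n : S \to S_n$ be the projections, which are surjective, and let $V_n$ be the set of vertices of $S_n$. For $v \in V_n$ choose $q_v \in \pi_n^{-1}(v)$ and let $f_v$ be the composition of $\pi_n$ with the barycentric coordinate of $v$. The contraction $E_n\rho_n$ fixes every affine function which factors through $\pi_k$ for some $k \leq n$. The functions that factor through some $\pi_k$ are dense in $A(S)$, so $E_n\rho_na \to a$ for all $a \in A(S)$.

Enlarge $V_n$ by finitely many elements $v$ with $f_v = 0$, chosen such that the points $q_v$ are $1/n$-dense in $S$ for a fixed metric. This does not change $E_n\rho_n$. Apply Lemma \ref{exist} with matrices $Q_n$ whose entries are all positive. Then all entries of $P_n$ are positive, and $p$ is faithful by \eqref{consistent}. The limit set is $S$ by the choice of the points $q_v$. The theorem follows from Proposition \ref{main}.
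\end{proof}

\begin{cor}\label{polish} A topological space is homeomorphic to the minimal Martin boundary of a hyperbolic Riemann surface if and only if it is a non-empty Polish space.
\end{cor}
\begin{proof} The extreme points of a metrizable compact convex set form a non-empty $G_\delta$ set, and hence a Polish space. Conversely, by the theorem of Choquet and Haydon, \cite{Ha}, every non-empty Polish space is homeomorphic to the extreme boundary of a metrizable Choquet simplex. Apply Theorem \ref{simplex} to this simplex.
\end{proof}

Theorem \ref{measure} and Theorem \ref{simplex} treat the two extreme positions of the Martin boundary inside the simplex, and Proposition \ref{main} gives a sufficient condition for the positions in between. We do not have a description of all of them.

\begin{q} Let $S$ be a metrizable Choquet simplex. Which closed subsets of $S$ are the image of the Martin boundary of a Riemann surface $R$ under an affine homeomorphism $H(R,o) \to S$?
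\end{q}

\end{document}
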